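# The Gap at the Reaction Front for Diffusion-Limited Two-Species Annihilation in One Dimension: Convergence to the Steady State and Exact Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The reaction A+B→0 is studied for Brownian particles on a line, with equal diffusion constants $D$ and initially separated reagents. The configuration seen from the front is proved to converge, on the scale $(D/J)^{1/2}\propto t^{1/4}$, to that of a steady front carrying the current $J$. The limit depends neither on the initial densities nor on the presence of Poisson noise. Every moment of the gap $l$ between the two species scales with this length, with no logarithmic correction. In these units the limiting law satisfies $\log P(l>r)\sim -r^2/4$ for large $r$, while $r^2/4-P(l<r)$ is of exact order $r^{7/2}$ for small $r$. The Rayleigh law fitted to simulations by Cornell is therefore correct to leading order at both ends, with one and the same width, but it is not exact.

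## I. INTRODUCTION

When the reagents of the reaction A+B→0 start on opposite sides of the origin, they are consumed in a narrow front, whose scaling has been studied since the work of Gálfi and Rácz [1]. If both species have diffusion constant $D$, the difference of their mean densities solves the diffusion equation. The current $J(t)\propto t^{-1/2}$ that feeds the front is then known exactly. The usual next step is quasistatic: the front at time $t$ is replaced by a steady front [2] carrying the current $J(t)$. In one dimension, with reaction on contact, the only length available is
$$\lambda=(D/J)^{1/2}\propto t^{1/4}.\tag{1}$$
Scaling and renormalization-group arguments support this as the width of the front [3–5].

On a line every A remains to the left of every B. The front can thus be described by the distance $l$ between the rightmost A and the leftmost B, and by their midpoint $m$. Araujo *et al.* [6] reported $l\sim t^{1/4}$ but $m\sim t^{3/8}$. Cornell [7] found larger simulations to be consistent with $t^{1/4}$ for all lengths, with or without noise in the initial state. He fitted the law of $m$ to a Gaussian, and that of $l$ to the Rayleigh form
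$$P_l(l)=\frac{2l}{l_0^2}\,e^{-l^2/l_0^2}.\tag{2}$$
He left open the problem of justifying the quasistatic replacement.

The closest later work is that of Barkema, Howard and Cardy [8], building on Ref. [9]. From a Langevin equation they argued that the centre of the front is Gaussian with width $t^{1/4}(\log t)^{1/2}$. They also found numerically that the distance between successive reactions scales as $\lambda$. On this picture the front has no limit on the scale $\lambda$ in the laboratory frame, and the quasistatic hypothesis has to be stated in a frame that follows the front. I know of no published proof that a limit exists in that frame, and of no derivation of Eq. (2). A Rayleigh law does hold for the distance from a *fixed* trap to the nearest particle [10], but two such independent distances would give $P(l<r)\propto r^4$, in conflict with Eq. (2).

In this paper, I first prove the quasistatic hypothesis in the frame of the front, with a power-law error bound. I then find the behaviour of the limiting gap law at small and large separations. Both ends select $l_0=2\lambda$ in Eq. (2). However, encounters of three particles produce a non-analytic term, which shows that Eq. (2) cannot be exact.

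## II. BROWNIAN MODEL

### A. Description of Model

The particles follow independent Brownian paths with generator $D\partial_x^2$, and an A and a B are removed when they meet. Initially the A's fill $x<0$ with density $a_0$, and the B's fill $x>0$ with density $b_0$. They form either Poisson processes, or any fixed arrangement in which the number of particles in each interval differs from its nominal value by at most a constant. I call this a *step system*.

Let $\psi$ be the signed counting measure, with charge $+1$ for B and $-1$ for A, and let $|\psi|$ count all particles. The mean of $\psi$ solves the diffusion equation. It vanishes at $x_f=2\zeta\sqrt{Dt}$, where $\operatorname{erf}\zeta=(a_0-b_0)/(a_0+b_0)$, and the current there is
$$J=\tfrac12(a_0+b_0)\,e^{-\zeta^2}\sqrt{D/\pi t}.\tag{3}$$

Fix the observation time $t$. Measure positions from $x_f(t)$ in units of $\lambda$, and times from $t$ in units of $1/J$. Then $D=J=1$, and the reduced time $u$ runs over $[-T,0]$, where $T=Jt\propto t^{1/2}$. I call $T$ the *age* of the system.

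The steady front is represented by the *linear system*. It starts at time $-T$ from a Poisson process of density $|x|$, with A's on the left of the origin and B's on the right. Its mean charge density is $x$ at all times.

Put $\kappa=1$ for a step system and $\kappa=0$ for the linear system. For a step system, the mean charge density $\bar\psi$ is $\sqrt T$ times a bounded function of $(x/\sqrt T,u/T)$, with bounded derivatives for $u\ge -T/2$. In both cases, therefore,
$$|\bar\psi(x,u)|\le Cw(x,u),\qquad w(x,u)=1+|x|+\kappa|u|/\sqrt T,\tag{4}$$
$$|\bar\psi(x,u)-x|\le C\kappa\,(x^2+|u|)/\sqrt T\qquad(u\ge -T/2).\tag{5}$$
Here and below $T$ is large, and $c,C$ are positive constants independent of $T$.

Let $X(u)$ and $Y(u)$ be the positions of the rightmost A and the leftmost B, so that $l=Y-X$ and $m=(X+Y)/2$. For $\Lambda\ge1$, the *front record* at time $u$ consists of $l(u)$ and the history of the configuration in the box
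$$[m(u)-\Lambda,\,m(u)+\Lambda]\times[u-\Lambda^2,\,u].$$
Positions in the record are measured from $m(u)$, and times from $u$.

### B. Results

**Theorem 1.** *For each $\Lambda$ there is a law $P_*$ with the following property. For any step or linear system, any $u\in[-\sqrt T,0]$ and any $\Lambda\le T^{1/100}$, the law of the front record is within $CT^{-1/20}$ of $P_*$ in total variation. All moments of $l(u)$ converge to those under $P_*$, which are finite.*

In physical units, $\langle l^q\rangle^{1/q}\sim c_q\lambda$ with universal constants $c_q$, and the error in total variation is $O(t^{-1/40})$.

**Theorem 2.** *For $0<r\le1$,*
$$\frac{r^2}{4}-Cr^{7/2}\le P_*(l<r)\le\frac{r^2}{4}-c\,r^{7/2}.\tag{6}$$
*For all sufficiently large $r$,*
$$-\frac{r^2}{4}-Cr^{5/4}\le\log P_*(l>r)\le-\frac{r^2}{4}+Cr^{49/25}.\tag{7}$$

Equation (2) gives $P(l<r)=r^2/l_0^2+O(r^4)$. It is therefore incompatible with Eq. (6), whatever the value of $l_0$.

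## III. THE EFFECT OF DENSITY FLUCTUATIONS

Write $p_s$ for the heat kernel of $\partial_x^2$, $P_s$ for its semigroup, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Continue the path of each particle after it has reacted, and call these the *free paths*. Only finitely many free A-paths meet B-paths by time 0. The process is thus well defined, and on bounded regions it agrees with any sufficiently large finite truncation.

The number of free paths in an interval is Poisson, or a sum of independent Bernoulli variables. Hence, for $I\subset[x-1,x+1]$ and $q\ge1$,
$$\big\||\psi_u|(I)\big\|_q\le C\big(q+|I|(\sqrt T+|x|)\big).\tag{8}$$
For $x\ge T$, except with probability $Ce^{-cx}$, no free A-path reaches $x/4$ and some free B-path stays in $[x/4,x]$. Together with the mirror statement, this gives the crude bound
$$P\big(\sup_u\max(|X|,|Y|)>x\big)\le Ce^{-cx}\qquad(x\ge T).\tag{9}$$

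A reaction removes two opposite charges from the same point. Consequently $v\mapsto\langle\psi_v,P_{u-v}f\rangle$ is a continuous martingale, with quadratic variation
$$2\int\big\langle|\psi_v|,(\partial_xP_{u-v}f)^2\big\rangle\,dv.\tag{10}$$
This is the exact counterpart of the Langevin equation of Refs. [8,9]. I shall use the inequality $\|M\|_q\le C\sqrt q\,\|[M]\|_q^{1/2}$, valid for $q\ge2$ and any continuous martingale $M$ started at zero [11].

**Proposition 1.** *For $q\ge\log T$, $u\in[-T,0]$, all $x$, and $-T\le a<b\le T$,*
$$\big\||\psi_u|([x,x+1])\big\|_q\le Cq\log T\;w(x,u),\tag{11}$$
$$\Big\|\psi_u(a,b]-\int_a^b\bar\psi(y,u)\,dy\Big\|_q\le Cq\log T\,\sqrt{(1+b-a)\big(w(a,u)+w(b,u)\big)}.\tag{12}$$

*Proof.* Let $\Gamma$ be one plus the supremum over $x,u$ of $\||\psi_u|([x,x+1])\|_q/w(x,u)$. It is finite by Eq. (8). Put $d=b-a$ and $W=w(a,u)+w(b,u)$, so that $W\ge d$. Let $\phi_s=P_s1_{(a,b]}$.

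By Eq. (8), replacing the indicator of $(a,b]$ by $\phi_{1/T^2}$ changes the left side of Eq. (12) by at most $Cq$. Apply the martingale with $f=\phi_{1/T^2}$. At time $v$ the test function is $\phi_s$, with $s=T^{-2}+u-v$, and
$$w(y,v)\le W+|y-a|+\sqrt s.$$
The same bound holds with $b$ in place of $a$.

For a fixed initial arrangement, the initial value of the martingale differs from the integral against $\bar\psi$ by $O(1)$, because $\phi_s$ has total variation at most 2. For Poisson data its variance is
$$\int|\bar\psi(y,-T)|\,\phi_s^2\,dy\le C\min(1,d/\sqrt s)\,d\,(W+\sqrt s)\le CdW.$$
By Bernstein's inequality, its centred $q$-norm is then at most $C(q+\sqrt{qdW})$.

Next, $\phi_s'=p_s(\cdot-a)-p_s(\cdot-b)$. Covering the line by unit intervals gives
$$\big\|\langle|\psi_v|,\phi_s'^2\rangle\big\|_q\le C\Gamma\times\begin{cases}W/s,&s\le1,\\ W/\sqrt s,&1\le s\le d^2,\\ d^2s^{-3/2}(W+\sqrt s),&s\ge\max(1,d^2).\end{cases}$$
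The integral over $T^{-2}\le s\le T+1$ is at most $C\Gamma(1+d)W\log T$. The left side of Eq. (12) is therefore at most
$$Cq+C\sqrt{q\,\Gamma\,(1+d)\,W\log T}.\tag{13}$$

It remains to bound $\Gamma$. For $|x|\ge\sqrt T$, Eq. (8) bounds the ratio defining $\Gamma$ by $Cq$. For smaller $|x|$, divide $(x-1,x+1]$ into $2\lceil T\rceil$ equal cells. The charge changes sign only once. Hence $|\psi_u|([x,x+1])$ is at most twice the largest absolute charge of an interval made of cells, plus the largest occupation of a cell.

A maximum over $CT^2$ variables costs a factor $(CT^2)^{1/q}\le C$ in the $q$-norm. Equations (4), (8) and (13) then give
$$\Gamma\le Cq+C\sqrt{q\,\Gamma\log T}.$$
So $\Gamma\le Cq\log T$, which proves both claims. ∎

Call a probability *negligible* if it is $O(T^{-k})$ for every $k$. Write $U\prec V$ if, for some $C$, the bound $|U|\le(\log T)^CV$ fails only with negligible probability. Put $L=T^{1/4}$.

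Take $q=(\log T)^2$ in Eq. (12), use Eq. (5), and apply a union bound on a grid of mesh $1/T$, filling in the cells by Eq. (8). For each $u\in[-2L^2,0]$ this gives
$$\psi_u(a,b]-\tfrac12(b^2-a^2)\prec\sqrt{(1+b-a)(1+|a|+|b|)},\tag{14}$$
simultaneously for all real $a<b$ with $|a|,|b|\le L\log T$.

If $K$ is a large enough power of $\log T$, it follows that $(0,K]$ contains a B and $(-K,0]$ contains an A. Thus
$$X(u)\prec1,\qquad Y(u)\prec1.\tag{15}$$
This already excludes $m\sim t^{3/8}$ for the present model.

## IV. CONVERGENCE TO THE STEADY FRONT

### A. Coupling of Two Systems

In this subsection an *annihilating system* is any finite collection of positive and negative Brownian charges in which opposite charges annihilate on contact. The charges need not be segregated. Couplings and block arguments of the kind used in Lemmas 1 and 3 go back to Bramson and Lebowitz [12]; see also Ref. [13].

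**Lemma 1.** *Two annihilating systems $\psi,\psi'$ can be coupled so that $\xi=\psi-\psi'$ is again an annihilating system.*

*Proof.* Whenever two untied particles of the same species, one from each system, are at the same point, tie them and move them together. Use independent Brownian motions for different tied pairs and untied particles. Each system then has the correct law.

The charges of $\xi$ are the untied particles, with the signs of those in $\psi'$ reversed. When two opposite charges of $\xi$ meet, they either react or become tied, so both disappear from $\xi$. When an untied particle meets a tied pair of the other species, it reacts with one member. The other member is left untied at the same point, carrying the same charge of $\xi$. No other encounter affects $\xi$. ∎

In the next two lemmas $1\le M\le T$.

**Lemma 2.** *Suppose that each interval $[x,x+1]$ holds at most $(T+|x|)^C$ particles. Delete those with $|x|>M\log T$. The law of the history in $|x|\le\frac12M\log T$, over a time $M^2$, changes by a negligible amount in total variation.*

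*Proof.* By Lemma 1, the discrepancies form a subset of independent Brownian paths started from the deleted particles. The expected number of these that reach the region is negligible. For an infinite segregated system, pass to the limit of finite truncations. ∎

**Lemma 3.** *Let $\xi$ start with at most $T^C$ particles, all in $|x|\le M\log T$. Suppose that $|\xi(I)|\le K$ for every interval $I$, where $K\ge1$. After a time $M^2/2$, the number of particles is $\prec K$.*

*Proof.* The ordered sequence of signs changes only by the deletion of adjacent opposite signs. The bound $|\xi(I)|\le K$ therefore holds at all times.

Apart from a negligible event, all paths stay in $|x|\le2M\log T$. Cover this region by $n=\lceil4(\log T)^2\rceil$ blocks of length $h=M/\log T$, and divide time into steps of length $h^2$.

Suppose a step starts with $N\ge2nK$ particles. Pairing opposite charges within each block gives at least $(N-nK)/2\ge N/4$ disjoint pairs. The free paths of each pair meet during the step with probability at least $c$, independently of the other pairs. If they meet, at least one of the two particles has reacted. So a fixed fraction of the particles disappears, except with the negligible probability $e^{-cN}$.

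There are $\lfloor(\log T)^2/2\rfloor$ steps. This is more than enough to bring $N$ from $T^C$ to below $2nK$. ∎

**Lemma 4.** *If $\xi_0$ has $N$ particles, then $\|\xi_s(I)-\langle\xi_0,P_s1_I\rangle\|_q\le Cq\sqrt N$ for every interval $I$ and $q\ge2$.*

*Proof.* The quadratic variation (10) is at most $\sum_iV_i$. Here $V_i$ is the quadratic variation of the martingale $P_{s-v}1_I$ evaluated along the $i$th free path. That martingale takes values in $[0,1]$, so the conditional mean of the remaining part of $V_i$ never exceeds 1. Iterating this bound gives $EV_i^k\le k!$. Hence $\|\sum_iV_i\|_q\le CqN$. ∎

### B. Comparison of Two Fronts

Lemma 1 alone leaves a density of discrepancies that need not be small. The idea is that this density is almost constant near the front. Since the mean profile is linear, a constant can be removed by translating one of the systems.

**Proposition 2.** *Take two step or linear systems, of ages $T$ and $T'\in[T,2T]$. Their front records at any two times in $[-\sqrt T,0]$, with $\Lambda\le T^{1/100}$, are within $CT^{-1/20}$ in total variation.*

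*Proof.* Shift time so that both records are taken at time 0. Equations (14) and (15) then hold for both systems at each time in $[-L^2,0]$.

*First coupling.* At time $-L^2$, take the systems to be independent and delete all particles with $|x|>L\log T$. Call the results $\chi$ and $\chi'$. By Lemma 2 it suffices to compare these, and they inherit Eqs. (14) and (15) in $|x|\le\frac12L\log T$.

Couple them by Lemma 1, and put $\xi=\chi-\chi'$. By Eq. (14), $\xi(I)\prec L$ simultaneously for all intervals. By Lemma 3, the number $N$ of discrepancies at time $-L^2/2$ satisfies $N\prec L$.

Put $L_1=L^{3/4}$ and
$$g=P_{L^2/2-L_1^2}\,\xi_{-L^2/2},\qquad\delta=g(0).$$
Then $|g|\le CN/L\prec1$ and $|g'|\le CN/L^2\prec1/L$. Since $L_1^2/L=L^{1/2}$, Lemma 4 gives, at time $-L_1^2$,
$$\xi(I)-\delta|I|\prec L^{1/2}\qquad\text{for all }I\subset[-L_1\log T,\,L_1\log T].\tag{16}$$
To see this, first take integer endpoints. Then note that each unit interval holds $\prec1$ discrepancies, because it holds on average at most $CN/L$ of their free paths.

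*Translation.* At time $-L_1^2$, define $\chi''(I)=\chi'(I+\delta)$. For $a,b$ in the range of Eq. (16),
$$\chi''(a,b]-\chi'(a,b]=\chi'(b,b+\delta]-\chi'(a,a+\delta],$$
where the intervals are oriented if $\delta<0$. By Eq. (14), the right side equals $\delta(b-a)$ with an error $\prec L_1^{1/2}$. Subtracting from Eq. (16) gives
$$(\chi-\chi'')(I)\prec L^{1/2}\tag{17}$$
for all intervals in that range.

*Second coupling.* From time $-L_1^2$ onwards, couple $\chi$ with $\chi''$ by Lemma 1. The shift $\delta$ is already determined at that time. Translating $\chi''$ back therefore gives a correct continuation of $\chi'$, and the translation does not alter the front record.

Apply Lemmas 2 and 3, with $M=L_1$, to the annihilating system $\chi-\chi''$. Its particles outside $|x|\le L_1\log T$ can be ignored. By Eq. (17), the number of the others left at time $-L_1^2/2$ is $\prec L^{1/2}$.

Put $\Lambda_*=T^{1/100}$. Each remaining discrepancy visits the box $[-2\Lambda_*,2\Lambda_*]\times[-\Lambda_*^2,0]$ with probability at most $C\Lambda_*/L_1$. The two systems thus agree throughout the box, except with probability at most
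$$(\log T)^C\,\Lambda_*L^{-1/4}=(\log T)^C\,T^{1/100-1/16}\le CT^{-1/20}.$$
By Eq. (15) and $\delta\prec1$, both fronts lie within a power of $\log T$ of the origin. Agreement in the box therefore implies that the records are equal. ∎

### C. The Limit and Its Moments

Sum the bound of Proposition 2 over linear systems of ages $T,2T,4T,\dots$. This shows that the laws of the record form a Cauchy family, within $CT^{-1/20}$ of a limit $P_*$. Comparing a step system with the linear system of the same age gives the first part of Theorem 1.

Let $n_d$ be the number of particles within distance $d\ge1$ of $m$. Equations (11) and (15), with Eqs. (8) and (9) on the negligible exceptional event, give
$$\|l\|_k\le C_k(\log T)^C,\qquad\|n_d\|_k\le C_kd^2(\log T)^C.$$
By the Cauchy–Schwarz inequality and Proposition 2, the values of $El^k$ in two systems of comparable age differ by at most $C_k(\log T)^{Ck}T^{-1/40}$. These errors are summable over dyadic ages. All moments of $l$ are thus bounded and converge, which completes the proof of Theorem 1. ∎

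The same summation applies to $n_d^k$, starting from an age of order $d^{100}$. For smaller ages the direct bound above suffices. Uniformly in $T$ and in $u\in[-\sqrt T,0]$, we obtain
$$\|n_d\|_k\le C_kd^3.\tag{18}$$

## V. SMALL SEPARATIONS

### A. Two Balance Relations

Use the linear system during the interval $[-S,0]$, with $S=\sqrt T/2$. An overbar denotes the time average over this interval. Fix $r\le1$ and let $T\to\infty$. By Theorem 1, $\overline{P(l<r)}\to P_*(l<r)$.

The mean number of reactions in the interval is $S(1+o(1))$. To see this, take a smooth function $g$ equal to 1 on $(-\infty,L]$ and to 0 on $[2L,\infty)$. Let $B_u$ be the counting measure of the B's, and $z_k$ the reaction points. Itô's formula gives
$$E\sum_kg(z_k)=E\langle B_{-S},g\rangle-E\langle B_0,g\rangle+\int_{-S}^0E\langle B_u,g''\rangle\,du.$$
The mean charge density is exactly $x$. By Eqs. (11) and (15), the first two terms therefore cancel up to a power of $\log T$. The last term is $S\int_0^\infty xg''dx=S$, up to a negligible error.

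A reaction to the right of $L$ requires an A that is beyond $L/2$ at the preceding integer time, or one that moves a distance $L/2$ in unit time. The mean number of such reactions is negligible, which proves the claim.

Between reactions, Tanaka's formula gives $dl=2\,d\mathcal W-d\Theta$, where $\mathcal W$ is a standard Brownian motion. The increasing process $\Theta$ is half the sum of two collision local times: that of the two leftmost B's and that of the two rightmost A's.

Put $f(l)=\frac12(r-l)_+^2$. At a reaction, $f(l)$ jumps from $r^2/2$ to a non-negative value. Itô's formula, divided by $S$, yields
$$2\,\overline{P(l<r)}+\frac1S\,E\int_{-S}^0(r-l)_+\,d\Theta\le\frac{r^2}{2}+o(1).\tag{19}$$
In particular, $P_*(l<r)\le r^2/4$.

Now sum $f(y-x)$ over *all* surviving AB pairs. This sum has no local-time term, and its mean is bounded by Eq. (18). It falls by at least $r^2/2$ at each reaction. If $N_2$ counts the AB pairs at distance less than $r$, then
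$$2\,\overline{EN_2}\ge r^2/2-o(1).$$

Let $N_3$ count the surviving ABB and AAB triples of diameter less than $r$. Each pair counted by $N_2$, other than $(X,Y)$, gives a different such triple: add $Y$ if it is absent from the pair, and otherwise add $X$. Thus $N_2\le1_{\{l<r\}}+N_3$, and
$$\overline{P(l<r)}\ge r^2/4-\overline{EN_3}-o(1).\tag{20}$$

### B. Encounters of Three Particles

I use the standard mapping of three walkers onto a wedge [14]. For an A at $x$ and two B's at $y,y'$, project $(x,y,y')$ onto the plane orthogonal to $(1,1,1)$. The projection is a planar Brownian motion, independent of the centre of mass. The region $x<\min(y,y')$ becomes a wedge of angle $2\pi/3$.

In polar coordinates, the absorbing heat kernel of this wedge at unit time is [15]
$$\frac{3}{2\pi}\,e^{-(\rho^2+\rho_0^2)/4}\sum_{n\ge1}I_{3n/2}\Big(\frac{\rho\rho_0}{2}\Big)\sin\frac{3n\theta}{2}\,\sin\frac{3n\theta_0}{2}.$$
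Since $I_\nu(z)\le(z/2)^\nu e^z/\Gamma(\nu+1)$, this is at most $C\rho^{3/2}e^{-\rho_0^2/8}$ for $\rho\le1$.

A triple counted by $N_3$ has $\rho<r$, and has stayed in the wedge during the preceding unit of time. Given its earlier position, this has probability at most $Cr^{7/2}e^{-\rho_0^2/8}$. A triple with $\rho_0\le d$ contains both species, and so lies within $2d$ of the front. By Eq. (18),
$$EN_3\le Cr^{7/2}\sum_{d\ge1}e^{-(d-1)^2/8}\,En_{2d}^3\le Cr^{7/2}.$$
With Eq. (20), this proves the lower bound in Eq. (6).

For the upper bound it suffices, by Eq. (19), to show that
$$E\int_{u+1}^{u+2}(r-l)_+\,d\Theta\ge c\,r^{7/2}\qquad(-S\le u\le-2).\tag{21}$$
Fix $k$ so large that, for all large $T$, the following hold together at time $u$ with probability at least $1/2$:

- $l\ge1/k$. This is possible by Theorem 1, since $P_*(l<1/k)\le1/(4k^2)$.
- $n_k\ge3$. This follows from Theorem 1 and from Eq. (14) at age $k^{100}$.
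- $n_d\le kd^5$ for all integers $d\ge1$. This follows from Eq. (18).

Choose $X$, $Y$ and a third particle within distance $k$ of $m=m(u)$. By symmetry we may take the third to be a B. Impose the following conditions on the free paths:

- No particle crosses $m$ during $[u,u+1]$.
- At time $u+1$, the chosen A lies in $[m-2,m-1]$ and the chosen B's lie in $[m+1,m+2]$.
- All other particles avoid $[m-20,m+20]$ during $[u+1,u+2]$.

Each particle meets its conditions with probability at least $c(k)>0$. One that starts at a large distance $d$ fails with probability at most $Ce^{-d^2/C}$. The paths are independent and $n_d\le kd^5$, so the joint probability is bounded below.

During $[u+1,u+2]$, require also that the centre of mass of the triple stays within 10 of $m$. This has probability bounded below. As long as the projection stays in the sector $\rho<10$ of the wedge, the triple is isolated. Then $l=\min(y,y')-x$, and $d\Theta$ is half the local time of $y-y'$ at zero.

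In a bounded Lipschitz domain, the absorbing heat kernel at any fixed positive time is bounded below by a constant times $\varphi\otimes\varphi$, where $\varphi$ is the ground state [16]. The semigroup property makes this bound uniform for times in $[1/2,1]$. For the sector, $\varphi\propto J_{3/2}(\text{const}\cdot\rho)\sin(3\theta/2)$. It is bounded below at the possible starting points. On the bisector $y=y'$, where $\rho=\sqrt{2/3}\,l$, it is at least $c\,l^{3/2}$ for $l\le1$.

The occupation formula for local time now bounds the left side of Eq. (21) below by
$$c\int_0^r(r-l)\,l^{3/2}\,dl=c'\,r^{7/2}.$$
This completes the proof of Eq. (6). ∎

## VI. LARGE SEPARATIONS

If the front were a fixed absorbing point, the probability of emptying $(-r/2,r/2)$ would be $e^{-r^2/4}$. The difficulty is to show that a moving front cannot open a gap more cheaply.

Throughout this section $r$ is large, and the system is the linear one of age
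$$T=e^{20r^2}.$$
By Theorem 1, $P(l(0)>r)$ differs from $P_*(l>r)$ by at most $Ce^{-r^2}$. It is therefore enough to prove Eq. (7) for this system. Write $s=-u$ and $Q(s)=r^2+s$.

Take $q=100r^2$ in Proposition 1 and apply Markov's inequality. At any prescribed set of at most $2T$ times, except with probability $Ce^{-80r^2}$,
$$|X|,|Y|\le Cr^4,\qquad|\psi|([x,x+1])\le r^5(1+|x|)^2\quad\text{for all integers }x.\tag{22}$$

### A. Pinning the Front

The next lemma is similar in spirit to the "Pascal principle" for trapping [17]. Its proof uses the symmetry-and-convexity argument behind Anderson's inequality [18].

**Lemma 5.** *Fix finitely many times $u_j$ and real numbers $g_j$. Let $E_\mu$ be the event that $X(u_j)\le\mu_j-g_j$ and $Y(u_j)\ge\mu_j+g_j$ for all $j$. Then $P(E_\mu)\le P(E_0)$ for every vector $\mu$.*

*Proof.* Start with $n$ particles of each species, whose distances from the origin are independent with density $y/n$ on $[0,\sqrt{2n}]$. As $n\to\infty$, the initial state converges to the Poisson state in total variation on bounded sets. By the argument for Eq. (9), the effect of distant particles is small uniformly in $n$. It therefore suffices to treat finite $n$.

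Given a matching of the A's with the B's, label the matched free paths $x_i,y_i$, and let $\tau_i$ be their first meeting time. Call the matching *compatible* if
$$x_i(u)<y_{i'}(u)\qquad\text{for all }i\ne i'\text{ and }u\le\min(\tau_i,\tau_{i'},0).$$
Almost surely, a matching is compatible exactly when it contains all the pairs that actually react. In that case the number of reactions is $k=\#\{i:\tau_i\le0\}$, and there are $(n-k)!$ compatible matchings. By exchangeability,
$$P(E_\mu)=n!\;E\Big[\frac{1\{\text{the identity matching is compatible}\}\,1_{E_\mu}}{(n-k)!}\Big].\tag{23}$$

Put $c_i=(x_i+y_i)/2$ and $h_i=(y_i-x_i)/2$, and condition on all the paths $h_i$. This fixes the $\tau_i$ and $k$. The $c_i$ are then independent Brownian motions. Their initial densities are proportional to $h_i^2-c_i^2$ on symmetric intervals, and so are even and log-concave.

The joint law $\gamma$ of the $c_i$ is thus symmetric and log-concave [19]. That is, $\gamma(K)^2\ge\gamma(K')\gamma(K'')$ whenever $K\supset\frac12(K'+K'')$.

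The event in Eq. (23) is the set $K_\mu$ of paths $c$ such that
$$|c_i(u)-c_{i'}(u)|<h_i(u)+h_{i'}(u)\qquad\big(i\ne i',\ u\le\min(\tau_i,\tau_{i'},0)\big),$$
$$|c_i(u_j)-\mu_j|\le h_i(u_j)-g_j\qquad(\tau_i>u_j).$$
These conditions are jointly convex in $(c,\mu)$, so $K_0\supset\frac12(K_\mu+K_{-\mu})$. Also $K_{-\mu}=-K_\mu$. Hence $\gamma(K_0)\ge\gamma(K_\mu)$, and averaging over $h$ proves the lemma. ∎

### B. Upper Bound

Define a grid by $s_0=0$ and $s_{j+1}=\min\big(T,\,s_j+Q_j^{9/10}\big)$, where $Q_j=Q(s_j)$. Introduce a wall at distance $\rho(s)=Q(s)^{12/25}$, and put $\rho_j=\rho(s_j)$.

At most $Cr$ grid points have $s_j\le r^{10}$. Apply Lemma 5 at the corresponding times $-s_j$, with $g_0=r/2-1$ and $g_j=-1$ for $j\ge1$. If $l(0)>r$, then $E_\mu$ occurs with $\mu_j$ the integer nearest to $m(-s_j)$. By Eq. (22),
$$P(l(0)>r)\le Ce^{-80r^2}+(Cr^4)^{Cr}\,P(E_0).\tag{24}$$

Call the time window $[-s_{j+1},-s_j]$ *regular* if, at its start, $X\le\rho_j/2$, $Y\ge-\rho_j/2$, and the counting bound in Eq. (22) holds. If $E_0$ occurs and Eq. (22) holds at all grid times, every window is regular. Indeed, the front is pinned at the grid times with $s\le r^{10}$, and beyond these $\rho_j\ge cr^{24/5}\gg r^4$.

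In a regular window, call a particle that is alive at its start *fast* if it is an A whose free path reaches $\rho_j$, or a B whose free path reaches $-\rho_j$. Given the past, these events are independent. Since $\rho_j^2/(s_{j+1}-s_j)\ge Q_j^{3/50}$, the conditional mean number of fast particles is at most $\exp(-cQ_j^{3/50})$. The sum of these bounds over $j$ is at most $p=\exp(-c'r^{3/25})$.

Let $Z$ be the total number of fast particles in regular windows. Successive conditioning gives $E\,p^{-Z}\le e$. Hence
$$P(Z\ge r^{19/10})\le e\cdot\exp(-c'r^{101/50}).\tag{25}$$

Let $N$ count the free B-paths that stay above $\rho(s)$ at all times and end below $r/2-1$, together with the A-paths that satisfy the mirror conditions. On $E_0$ all these particles have reacted. If every window is regular, each of them reacted with a different fast particle, so $N\le Z$.

The variable $N$ is Poisson. Reversing the paths in time, its mean is
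$$\nu=2\int_{\rho(0)}^{r/2-1}E_x[\beta(T);\,\sigma>T]\,dx.$$
Here $\beta$ is a Brownian path started at $x$, and $\sigma$ is the first time at which $\beta(s)\le\rho(s)$. By optional stopping, the integrand equals $x-E_x[\rho(\sigma);\,\sigma\le T]$.

The wall is reached before the origin, so $P_x(\sigma>s)\le r/\sqrt s$. It follows that $E_x\rho(\sigma\wedge T)\le Cr^{24/25}$. Thus $r^2/4-Cr^{49/25}\le\nu\le r^2/4$, and
$$P(N\le r^{19/10})\le\exp\big(-\nu+Cr^{19/10}\log r\big)\le\exp\big(-r^2/4+Cr^{49/25}\big).$$
Together with Eqs. (22), (24) and (25), this proves the upper bound in Eq. (7).

### C. Lower Bound

A particle that survives to time 0 has had no effect on any other particle. A gap can therefore be made by deleting survivors from a typical history, and the cost of doing so can be estimated.

*Locating the front.* With probability tending to one, $|m(0)|\le Cr^4$, and both $X(-s)$ and $Y(-s)$ are within $Q(s)^{1/20}-1$ of $m(0)$ for every integer $s\in[0,T]$.

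For $s\ge r^{200}$ this follows from Eq. (22). For smaller $s$ it is a property of the front record with $\Lambda=r^{100}$. By Theorem 1, it may be checked in a system of age $\Lambda^{100}$. There it follows from Eq. (15), because any power of $\log r$ is smaller than $r^{1/10}$.

Consequently there is a fixed integer $x_0$, with $|x_0|\le Cr^4$, such that with probability at least $cr^{-4}$
$$|X(-s)-x_0|,\ |Y(-s)-x_0|\le Q(s)^{1/20}\qquad\text{for all integers }s\in[0,T].\tag{26}$$

*Finding reactions.* Use a new grid, $s_0=0$ and $s_{j+1}=s_j+\lceil Q_j^{1/5}\rceil$. Each complete window contains at least $cQ_j^{1/10}$ consecutive trial periods of length $\lceil Q_j^{1/10}\rceil$.

Suppose that Eq. (26) holds at the start of a trial. With conditional probability at least $c$, the free paths starting from $X$ and $Y$ meet during the trial while staying within $3Q_j^{1/20}$ of $x_0$. One of the two particles then reacts in this region. The probability that Eq. (26) holds but all trials fail in some window is at most $\sum_j\exp(-cQ_j^{1/10})\ll r^{-4}$.

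Put $H=[x_0-r/2,\,x_0+r/2]$, and let $G$ be the event that

- every complete window $j$ contains a reaction within $3Q_j^{1/20}$ of $x_0$, and
- at time 0, all survivors to the left of $H$ are A's and all those to the right of $H$ are B's.

We have shown that $P(G)\ge cr^{-4}$.

*Deleting survivors.* The free paths, marked by species, form a Poisson process $\omega$. Deleting the survivors that end in $H$ changes neither the reactions nor the occurrence of $G$. Every deleted B-path passes to the right of each reaction point at the time of that reaction, and every deleted A-path passes to the left. Let $\nu(\omega)$ be the total intensity of marked paths that end in $H$ and have this property.

For a Poisson process, the mean of a sum over distinct $k$-tuples of points is obtained by adding $k$ points and integrating them against the intensity. This is the Mecke formula [20]. Summing over the number $k$ of deleted paths gives
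$$P(G)\le E\Big[1_G\,1\{\text{no survivor in }H\}\sum_{k\ge0}\frac{\nu(\omega)^k}{k!}\Big]\le P(l(0)>r)\,\exp\big(\sup_G\nu\big).\tag{27}$$

*Bounding the intensity.* Fix a history in $G$. In each complete window choose one of the required reactions, at time $-t_j$. Let $\beta$ be a Brownian path started at $x$, and put $\eta=\beta-x_0$. Let $\sigma$ be the first $t_j$ at which $\eta(t_j)\le-3Q_j^{1/20}$, with $\sigma=\infty$ if there is none, and put $\tau=\sigma\wedge T$.

By time reversal, the B-paths contribute at most $\int_Hh(x)\,dx$ to $\nu$, where
$$h(x)=E_x[\beta(T)_+;\,\sigma=\infty].$$
This function is increasing. For $x_0\le x\le x_0+r/2$, optional stopping gives
$$h(x)\le x-x_0+E_x\,\eta(\tau)_-+|x_0|\,P_x(\tau=T).\tag{28}$$

Let $\Xi$ be one plus the supremum over $j$ of $Q_j^{-1/8}$ times the oscillation of $\beta$ on $[s_j,s_{j+1}]$. These intervals have length of order $Q_j^{1/5}$, so all moments of $\Xi$ are bounded uniformly in $r$. Comparing $\eta(s)$ with its value at the last $t_j$ before $s$, or at time 0 if there is none, gives
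$$\eta(s)\ge-C\,\Xi\,Q(s)^{1/8}\qquad(s\le\tau).$$

For $r^2\le s\le T$, distinguish whether or not $\Xi>(s/r^2)^{1/100}$. Use Markov's inequality in the first case and the reflection principle in the second. This yields
$$P_x(\tau\ge s)\le C(r^2/s)^{1/2-1/8-1/100}\le C(r^2/s)^{1/3}.$$
Hence $E_xQ(\tau)^{1/4}\le Cr^{1/2}$. By the Cauchy–Schwarz inequality, $E_x\eta(\tau)_-\le Cr^{1/4}$. The last term in Eq. (28) is exponentially small.

It follows that $h(x)\le(x-x_0)_++Cr^{1/4}$ on $H$. The A-paths are treated in the same way, so
$$\nu\le r^2/4+Cr^{5/4}\qquad\text{on }G.$$
Substitution in Eq. (27) proves the lower bound in Eq. (7), and completes the proof of Theorem 2. ∎

## VII. CONCLUSIONS

Seen from its own centre, the time-dependent front converges to the steady front with the same current. The initial densities and the initial noise leave no trace in the limit. The logarithmic wandering predicted in Ref. [8] does not enter the gap, whose moments all scale as $(D/J)^{1/2}$. This supplies, in the frame of the front, the justification asked for in Ref. [7].

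The coefficient of $r^2$ at small separations is fixed by the reaction rate. The coefficient of $r^2$ in the tail is fixed by the cost of emptying an interval. These two separate calculations lead to the same Rayleigh width,
$$l_0=2\sqrt{D/J},$$
which equals $2a_0^{-1/2}(\pi Dt)^{1/4}$ when $a_0=b_0$. This coincidence may account for the quality of the fit in Ref. [7]. The $r^{7/2}$ term shows that the fit is nevertheless an approximation.

The proofs concern Brownian particles with equal diffusion constants, and I have not transferred them to the lattice models used in simulations. The Gaussian law for $m$ is not addressed here. The error exponents in Theorem 1 and Eq. (7) are unlikely to be optimal. The amplitude of the $r^{7/2}$ term and the full form of the gap law remain to be found.
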